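\documentclass[11pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tors}{\operatorname{tors}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\tM}{\widetilde M}
\newcommand{\tK}{\widetilde K}

\title{Spines with few vertices:\\ volume entropy, $L^2$-Betti numbers, and the cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the $L^2$-Betti numbers, the Euler characteristic and the homology growth of a closed aspherical manifold are bounded by its minimal volume entropy, up to a dimensional constant. In particular they vanish when the minimal volume entropy does. The proof counts the vertices of a random spine in a covering. The same count shows that a smallest triangulation of the $n$-cube has $\sqrt{n!}$ simplices, up to an exponential factor.
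\end{abstract}

\section*{Introduction}

The volume entropy $\ent(M,g)$ of a closed Riemannian $n$-manifold is the exponential growth rate of the volume of balls in its universal covering. The \emph{minimal volume entropy} is, in the normalization used here,
$$\omega(M)=\inf_g\ \ent(M,g)^n\vol(M,g).$$
Gromov proved that the simplicial volume $\|M\|$ is at most a dimensional constant times $\omega(M)$~\cite{Gr82}. He also conjectured that an aspherical $M$ with $\|M\|=0$ has $\chi(M)=0$~\cite{Gr93}; see~\cite{LMR} for a survey. The conjecture predicts that $\omega(M)=0$ implies $\chi(M)=0$, and as far as we know this implication has remained open. Here we prove it, in the form of a linear bound on all the $L^2$-Betti numbers. Gromov's conjecture itself is not settled.

The closest earlier results replace entropy with a local hypothesis. Sauer bounded the $L^2$-Betti numbers of an aspherical manifold by its volume under a lower bound on the Ricci curvature~\cite{Sa09}. Sauer~\cite{Sa16} and Braun--Sauer~\cite{BS} obtained bounds on homology growth and on integral foliated simplicial volume, with constants that depend on the volume of the unit balls in the universal covering. Entropy gives no control of the balls of any fixed radius. Vanishing was also known in the presence of an amenable open cover of small multiplicity~\cite{Sa09,LMS}.

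Our strategy resembles that of Amendola and Martelli~\cite{AM}. They lift a spine of a non-orientable $3$-manifold to the orientable double covering, where its complement consists of two balls. They let these balls merge across one face, which destroys some vertices, and they find a good face by computing an average. We work in coverings of arbitrary degree and dimension. Each lifted ball receives an independent random height, the balls of low height swallow the others, and we compute the average number of vertices that remain. No statement of~\cite{AM} is needed, and our average is of a different kind from theirs.

The same average answers a second question. Let $\varphi(n)$ be the least number of simplices in a triangulation of $[0,1]^n$ with no additional vertices. Its study goes back to Mara~\cite{Ma}. The best upper bound known to us is $O(0.816^n\,n!)$, due to Orden and Santos~\cite{OS} after work of Haiman~\cite{Ha}. The best lower bound is $(n+1)^{(n-1)/2}$, due to Glazyrin~\cite{Gl} after work of Smith~\cite{Sm}. These differ by a factor of about $\sqrt{n!}$. We show that the lower order of magnitude is the true one, and we improve both bounds: see Table~\ref{table}.

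\begin{table}[t]
\begin{center}
\begin{tabular}{r|c|c}
 & earlier & here \\ \hline\hline
\phantom{\Big|}$\|M\|\leqslant$ & $n!\,n^{-n/2}\,\omega(M)$ & $C_n\,\omega(M)$ \\ \hline
\phantom{\Big|}$|\chi(M)|\leqslant$ \ ($M$ aspherical) & --- & $2^{n+1}C_n\,\omega(M)$ \\ \hline
\phantom{\Big|}$\varphi(n)\leqslant$ & $O(0.816^n\,n!)$ & $\pi^n\sqrt{n!}$ \\ \hline
\phantom{\Big|}$\varphi(n)\geqslant$ & $(\sqrt e-o(1))^n\sqrt{n!}$ & $(\pi/\sqrt e-o(1))^n\sqrt{n!}$ \\ \hline
\end{tabular}
\end{center}
\caption{The bounds. Here $C_n=e^{-n/2+O(\log n)}$, $\sqrt e=1.648\ldots$ and $\pi/\sqrt e=1.905\ldots$}
\label{table}
\end{table}

Several tools are borrowed from other fields. Our random heights are the exponential shifts used in graph clustering by Miller, Peng and Xu~\cite{MPX}. The resulting partitions are relatives of the Johnson--Mehl tessellations~\cite{Mo}, and of the Poisson--Voronoi tessellations applied to Cheeger constants in~\cite{BCP} and to cost in~\cite{FMW}. The integral that appears in our count is the one behind the spherical volume of Besson, Courtois and Gallot~\cite{BCG}, and behind the count of real zeros of random polynomials~\cite{EK}.

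The results are stated and proved in Section~\ref{main:section}, except for the counting lemma, which occupies Section~\ref{lemma:section}. The Appendix contains an approximation argument and the lower bound for the cube.

\section{Main statements}\label{main:section}

Manifolds called $M$ are closed, connected and smooth, of dimension $n\geqslant 1$. We write $\Gamma=\pi_1(M)$ and denote by $\tM$ the universal covering.

Let $M$ be oriented. The simplicial volume $\|M\|$ is the infimum of the $\ell^1$-norms of the real singular fundamental cycles, and $\|M\|_\Z$ is the same infimum over integral cycles. Given a measure-preserving action of $\Gamma$ on a standard probability space $\Omega$, a \emph{parametrised fundamental cycle} is a cycle $\sum a_i\otimes s_i$ in $L^\infty(\Omega;\Z)\otimes_{\Z\Gamma}C_n(\tM)$ that is homologous to an integral fundamental cycle with constant coefficients. The \emph{integral foliated simplicial volume} $\|M\|_\calF$ is the infimum of $\sum\int_\Omega|a_i|$ over all such actions and cycles~\cite{Sc,FLPS}.

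A \emph{residual tower} is a sequence of coverings $M_j=\tM/\Gamma_j$, where the $\Gamma_j$ are nested normal subgroups of finite index $d_j$ with trivial intersection. We set
$$C_n=\sqrt{\frac{n!}{(n+1)\,n^n}}.$$

\begin{teo}\label{main:teo}
Let $M$ be oriented.
\begin{enumerate}
\item We have $\|M\|\leqslant C_n\,\omega(M)$.
\item If $M$ is aspherical, then $\|M\|_\calF\leqslant C_n\,\omega(M)$.
\item If $M$ is aspherical, then $\limsup_j\|M_j\|_\Z/d_j\leqslant C_n\,\omega(M)$ for every residual tower.
\end{enumerate}
\end{teo}

\begin{cor}\label{main:cor}
Let $M$ be aspherical, orientable or not. Then
$$|\chi(M)|\leqslant\sum_k b_k^{(2)}(M)\leqslant 2^{n+1}C_n\,\omega(M).$$
If $M$ is orientable, then for every residual tower, every field $\F$ and every $k$,
\begin{align*}
\limsup_j\frac{\dim H_k(M_j;\F)}{d_j}&\leqslant 2^{n+1}C_n\,\omega(M),\\
\limsup_j\frac{\log|\tors H_k(M_j;\Z)|}{d_j}&\leqslant 2^{n+1}\log(n+1)\,C_n\,\omega(M).
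\end{align*}
\end{cor}

\begin{teo}\label{cube:teo}
We have
$$\Big(\frac\pi{\sqrt e}\Big)^n\sqrt{n!}\ e^{-O(n^{7/8})}\ \leqslant\ \varphi(n)\ \leqslant\ \pi^n\sqrt{\frac{n!}{n+1}}.$$
The lower bound holds for every covering of the cube by simplices contained in it.
\end{teo}

\begin{rem}
The first inequality of Theorem~\ref{main:teo} was known with the constant $n!/n^{n/2}$~\cite{BCG}, which is $\sqrt{(n+1)!}$ times ours. Only an exponential factor can still be gained. Indeed, a hyperbolic $M$ has entropy $n-1$ and $\|M\|=\vol(M)/v_n$, where $v_n\sim e\sqrt n/n!$~\cite{Gr82,HM}. So the best constant is at least $e^{-n+O(\log n)}$. We do not determine the exact exponential rate, either here or in Theorem~\ref{cube:teo}.
\end{rem}

Both theorems rest on one lemma, which we state after some definitions.

\paragraph{Weights and spines}
Let $U$ be a Riemannian $n$-manifold without boundary, not necessarily complete. Let $A$ be a finite set of \emph{labels}, each with a smooth \emph{weight} $w_i\colon U\to(0,\infty)$. Given \emph{heights} $h_i\in\R$, we put
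$$u_i=\log w_i-h_i$$
and say that $i$ \emph{wins} at $x$ if $u_i(x)\geqslant u_j(x)$ for all $j$. The \emph{chamber} of $i$ is the set where $i$ wins; it need not be a ball. The \emph{spine} is the set of points with at least two winners. A \emph{vertex} is a point with at least $n+1$ winners.

For a list $\sigma=(i_0,\ldots,i_k)$ of distinct labels, define
$$G_\sigma=(u_{i_1}-u_{i_0},\ldots,u_{i_k}-u_{i_0})\colon U\to\R^k.$$
The heights are \emph{generic} if they are pairwise distinct and $0$ is a regular value of every $G_\sigma$. Changing the heights translates $G_\sigma$ by an arbitrary vector, so almost all heights are generic by Sard's theorem. For generic heights no point has more than $n+1$ winners.

By \emph{random heights} we mean independent variables $h_i$ with
$$\Pr(h_i>t)=\exp(-e^t).$$
Finally, we set
$$\mu_i=\frac{w_i}{\sum_j w_j},\qquad v_i=\nabla\log w_i,\qquad \bar v=\sum_i\mu_iv_i,\qquad Q=\sum_i\mu_i\,(v_i-\bar v)(v_i-\bar v)^{T}.$$
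Thus $Q(x)$ is the covariance matrix of the gradients $v_i(x)$, written in an orthonormal basis.

\begin{lemma}\label{main:lemma}
For random heights, the expected number of vertices of the spine is at most
$$\sqrt{\frac{n!}{n+1}}\ \int_U\sqrt{\det Q}\ d\!\vol.$$
\end{lemma}

The bound does not involve the number of labels. We prove it in Section~\ref{lemma:section}, and now derive the theorems from it.

\paragraph{The spine of the universal covering}
Fix a metric on $M$ and a number $s$ larger than its entropy. For a function $f$ on $\tM$ and $\gamma\in\Gamma$, write $f_\gamma(x)=f(\gamma^{-1}x)$. Proposition~\ref{weights:prop} in the Appendix provides a smooth triangulation $K$ of $M$ and a continuous function $f\geqslant0$ on $\tM$ with the following properties. The support of $f$ is compact, $f$ is affine on each simplex of the lifted triangulation $\tK$, the sum $\sum_\gamma f_\gamma^2$ is nowhere zero, and
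\begin{equation}\label{gradient:eq}
4\sum_\gamma|\nabla f_\gamma|^2\leqslant s^2\sum_\gamma f_\gamma^2
\end{equation}
inside every $n$-simplex.

We use $\Gamma$ as the set of labels, with weights $w_\gamma=f_\gamma^2$. A label does not win at a point where its weight is zero. If all heights are equal, the chambers are the translates of a single one, and the spine is lifted from $M$. Different heights are available only in a covering, and they allow a chamber to swallow its neighbours.

For a simplex $\tau$ of $\tK$, let $A_\tau$ be the finite set of labels $\gamma$ such that $f_\gamma$ is not identically zero on $\tau$. Their weights are smooth and positive on the interior of $\tau$, so the definitions above apply there. If $\tau'$ is a face of $\tau$, then $A_{\tau'}\subset A_\tau$. We call $h\in\R^\Gamma$ \emph{generic} if its restriction to $A_\tau$ is generic on the interior of $\tau$, for every simplex $\tau$ of every dimension. Random heights are almost surely generic.

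Choose one lift of each $n$-simplex of $K$, and let $N(h)$ be the number of vertices of the spine in the interiors of these lifts. By~\eqref{gradient:eq} we have $\tr Q\leqslant\sum\mu_\gamma|v_\gamma|^2\leqslant s^2$, hence $\det Q\leqslant(s^2/n)^n$. Applying Lemma~\ref{main:lemma} to each simplex, we get
\begin{equation}\label{count:eq}
\E\,N(h)\leqslant C_n\,s^n\vol(M).
\end{equation}

\paragraph{The dual cycle}
The vertices of a spine are dual to simplices. We now make this precise at the level of chains. Let $C_*(\tK)$ be the complex of oriented simplicial chains. Let $B_*$ be the standard free resolution of $\Z$ over $\Z\Gamma$, so that $B_k$ has basis $\Gamma^{k+1}$.

Let $h$ be generic, and let $X_\sigma$ be the set where all the labels in $\sigma$ win. For each closed simplex $\tau$ the set $X_\sigma\cap\tau$ is compact and convex, because it is defined by inequalities between the affine functions $e^{-h_\gamma/2}f_\gamma$.

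Suppose that $\tau$ is an oriented $k$-simplex and that $\sigma$ is a list of $k+1$ distinct labels. By genericity $X_\sigma\cap\tau$ avoids $\partial\tau$ and is discrete, so it has at most one point. Let $\varepsilon(\tau,\sigma)$ be the sign of the Jacobian of $G_\sigma|_\tau$ at this point, and $0$ if there is no such point. This number is alternating in $\sigma$. We define
$$\Phi_h(\tau)=\sum_\sigma\varepsilon(\tau,\sigma)\,\sigma\ \in\ B_k,$$
where $\sigma$ runs over the subsets of $A_\tau$ with $k+1$ elements, each listed by increasing height. In particular, $\Phi_h$ sends a vertex of $\tK$ to its unique winner.

\begin{prop}\label{chain:prop}
For generic $h$, the map $\Phi_h\colon C_*(\tK)\to B_*$ is a chain map that preserves the augmentation. If $g\in\Gamma$ acts on heights by $(gh)_\gamma=h_{g^{-1}\gamma}$, then $\Phi_{gh}(g\tau)=g\,\Phi_h(\tau)$.
\end{prop}

\begin{proof}
Only the identity $\partial\Phi_h=\Phi_h\partial$ needs an argument. Let $\tau$ be an oriented $(k+1)$-simplex, and let $\sigma=(\gamma_0,\ldots,\gamma_k)$ be listed by increasing height. The coefficients of $\sigma$ in $\Phi_h(\partial\tau)$ and in $\partial\Phi_h(\tau)$ are respectively
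$$a=\sum_{\tau'}\varepsilon(\tau',\sigma)\qquad\text{and}\qquad b=\sum_{\gamma\notin\sigma}\varepsilon\big(\tau,(\gamma,\gamma_0,\ldots,\gamma_k)\big),$$
where $\tau'$ runs over the facets of $\tau$ with the boundary orientation.

If $J=X_\sigma\cap\tau$ is empty, then $a=b=0$. Otherwise genericity shows that $J$ is a segment. Each endpoint either lies inside a facet $\tau'$ and has no further winner, or lies inside $\tau$ and has exactly one further winner $\gamma$. These endpoints are precisely the points that contribute to $a$ and to $b$.

Orient $J$ by a tangent vector $\xi$, as follows: the basis $(\xi,e_1,\ldots,e_k)$ is positive in $\tau$ whenever $dG_\sigma$ sends $e_1,\ldots,e_k$ to the standard basis of $\R^k$.

At an endpoint inside a facet $\tau'$, we can take the $e_j$ tangent to $\tau'$. So $\varepsilon(\tau',\sigma)=1$ exactly when $\xi$ points outwards, that is, when the endpoint is the terminal one.

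At an endpoint with a further winner $\gamma$, the map $G_{(\gamma,\gamma_0,\ldots,\gamma_k)}$ has the same Jacobian as $(u_{\gamma_0}-u_\gamma,\,G_\sigma)$. The sign of this Jacobian is the sign of the derivative of $u_{\gamma_0}-u_\gamma$ along $\xi$. That function is non-negative on $J$ and vanishes at the endpoint, so the sign is $1$ exactly when the endpoint is the initial one.

In both cases the terminal endpoint contributes $1$ to $a-b$, and the initial one contributes $-1$. Hence $a=b$.
\end{proof}

\begin{proof}[Proof of \ref{main:teo}]
Let $z\in C_n(\tK)$ be the sum of the chosen lifts, positively oriented. It projects to a fundamental cycle of $M$, and $\|\Phi_h(z)\|_1\leqslant N(h)$. It suffices to prove each assertion with $\E N$ on the right-hand side. Indeed, we can then use~\eqref{count:eq}, let $s$ tend to the entropy, and take the infimum over all metrics.

We use the standard fact that two equivariant chain maps from a non-negative complex of free modules to a complex with no homology in positive degrees are equivariantly homotopic, if they agree on $H_0$. Note also that each coefficient of $\Phi_h(\tau)$ is a Borel function of finitely many heights, with values in $\{0,\pm1\}$.

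(1) The law of the random heights is $\Gamma$-invariant. So the average $\E\,\Phi_h$ is a $\Gamma$-equivariant chain map $C_*(\tK)\to B_*\otimes\R$ that preserves the augmentation. It therefore induces the classifying map $H_n(M;\Z)\to H_n(\Gamma;\R)$, and the image of $[M]$ has $\ell^1$-seminorm at most $\E N$. By Gromov's mapping theorem~\cite{Gr82}, this seminorm equals $\|M\|$.

(2) Now $\tM$ is contractible, and $\Gamma$ acts freely on $\Gamma^{k+1}$. By induction on $k$ we can choose singular simplices $\str(\gamma_0,\ldots,\gamma_k)$ in $\tM$, equivariantly and compatibly with faces. This gives a chain map $\str\colon B_*\to C_*(\tM)$ of norm at most $1$. An ordering of the vertices of $K$ gives an equivariant inclusion $\iota\colon C_*(\tK)\to C_*(\tM)$.

Let $\Omega=\R^\Gamma$, with the law of the random heights. Regarding the coefficients of $\str\Phi_h(\tau)$ as functions of $h$, we get a chain map
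$$\Psi\colon C_*(\tK)\to L^\infty(\Omega;\Z)\otimes_\Z C_*(\tM),$$
which is equivariant for the diagonal action. The target has homology $L^\infty(\Omega;\Z)$, concentrated in degree $0$. Both $\Psi$ and $1\otimes\iota$ send every vertex to the class of the constant function $1$, so they are equivariantly homotopic. Passing to coinvariants, we see that $\Psi(z)$ is a parametrised fundamental cycle. Its norm is at most $\E N$.

(3) Give independent random heights to the cosets $\Gamma_j\gamma$, and regard them as heights on $\Gamma$. There are finitely many orbits of sets $A_\tau$, and $\Gamma_j$ is normal. Hence for large $j$ every $A_\tau$ meets each coset at most once. On each simplex the heights then have the same law as before. So they are almost surely generic, and $M_j$ contains on average $d_j\,\E N$ vertices of the spine.

Choose generic heights $h$ for which this number of vertices is at most the average. The chain map $\str\Phi_h$ is $\Gamma_j$-equivariant and preserves the augmentation, so it is $\Gamma_j$-equivariantly homotopic to $\iota$. It sends the simplicial fundamental cycle of $M_j$ to an integral fundamental cycle of norm at most $d_j\,\E N$.
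\end{proof}

\begin{proof}[Proof of \ref{main:cor}]
We use three known inequalities, valid for every closed connected oriented $n$-manifold $W$. The first is $\sum_kb_k^{(2)}(W)\leqslant2^{n+1}\|W\|_\calF$~\cite[Corollary 5.28]{Sc}. The other two are
$$\dim H_k(W;\F)\leqslant2^{n+1}\|W\|_\Z,\qquad \log|\tors H_k(W;\Z)|\leqslant2^{n+1}\log(n+1)\|W\|_\Z,$$
see~\cite{Sa16,FLPS}. Since $\chi=\sum(-1)^kb_k^{(2)}$, the orientable case follows from Theorem~\ref{main:teo}. If $M$ is non-orientable, pass to the orientable double covering. This doubles the $L^2$-Betti numbers and at most doubles $\omega$.
\end{proof}

\paragraph{The cube}
The standard cubulation of the torus has one cube and one vertex. In the covering $\R^n/2\Z^n$ the $2^n$ corners of a cube become distinct vertices, and they can receive independent heights. It is enough to look at what happens in one cube.

\begin{proof}[Proof of \ref{cube:teo}]
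The lower bound is Proposition~\ref{lower:prop} in the Appendix. For the upper bound, take $U=\R^n$, the labels $p\in\{0,1\}^n$, and the weights $w_p(a)=e^{\langle a,p\rangle}$.

The lower convex hull of the points $(p,h_p)$ projects to a polyhedral subdivision of the cube, called a regular subdivision~\cite{DRS}. Its $n$-cells correspond to the affine functions $\ell(p)=t+\langle a,p\rangle$ such that $\ell(p)\leqslant h_p$ for all $p$, with equality on an affinely spanning set. The labels where equality holds are exactly the winners at $a$. For generic heights there are at most $n+1$ of them. So the subdivision is a triangulation, and its $n$-simplices correspond to distinct vertices of the spine.

We have $v_p=p$. Under the distribution $\mu_p(a)$ the coordinates of $p$ are independent, and the $i$-th one equals $1$ with probability $x_i=e^{a_i}/(1+e^{a_i})$. Hence $Q$ is diagonal with entries $x_i(1-x_i)$. Since $dx_i=x_i(1-x_i)\,da_i$, we get
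$$\int_{\R^n}\sqrt{\det Q}\,da=\Big(\int_0^1\frac{dx}{\sqrt{x(1-x)}}\Big)^n=\pi^n.$$
By Lemma~\ref{main:lemma}, some generic heights give at most $\pi^n\sqrt{n!/(n+1)}$ simplices.
\end{proof}

Avvakumov and Karasev observed that triangulations of the torus give formulas for the determinant~\cite{AK}. In characteristic zero, the best upper bound known to us for the tensor rank of the $n\times n$ determinant is the Bell number~\cite{HGJ}, which is $n^{n-o(n)}$.

\begin{cor}
The $n$-torus has a $\Delta$-complex structure with at most $(2\pi)^n\sqrt{n!}$ simplices of dimension $n$. Over every field, the tensor rank of the $n\times n$ determinant is at most $(2\pi)^n\sqrt{n!}$.
\end{cor}

\begin{proof}
Reflect a smallest triangulation of the cube in the hyperplanes $x_i\in\Z$, and order the vertices by their classes modulo $2$. This gives a $\Delta$-complex structure on $T^n=\R^n/2\Z^n$ with $2^n\varphi(n)$ simplices of dimension $n$. Represent each $\alpha\in H^1(T^n;\Z)=\Z^n$ by a simplicial cocycle $\bar\alpha$ that depends linearly on $\alpha$. The formula for the cup product gives
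$$\det(\alpha_1,\ldots,\alpha_n)=\langle\alpha_1\smile\cdots\smile\alpha_n,[T^n]\rangle=\sum_{[p_0,\ldots,p_n]}\pm\prod_{j=1}^n\bar\alpha_j([p_{j-1},p_j]).$$
This is an identity of multilinear forms with integer coefficients.
\end{proof}

\section{Random spines}\label{lemma:section}

In this section we prove Lemma~\ref{main:lemma}. We keep the notation introduced before its statement.

\paragraph{Vertices with given labels}
For a set $\sigma=\{i_0,\ldots,i_n\}$ of $n+1$ labels, let $D_\sigma(x)$ be the absolute value of the determinant with columns $(1,v_{i_j}(x))\in\R^{n+1}$. Let $N_\sigma$ be the number of points of $U$ at which all the labels in $\sigma$ win.

\begin{lemma}\label{exact:lemma}
For random heights,
$$\E\,N_\sigma=n!\int_UD_\sigma\prod_{i\in\sigma}\mu_i\ d\!\vol.$$
\end{lemma}

\begin{proof}
All the labels in $\sigma$ win at $x$ if and only if there is a number $t$, necessarily unique, such that
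$$h_i=\log w_i(x)+t\quad\text{for }i\in\sigma,\qquad h_i\geqslant\log w_i(x)+t\quad\text{for }i\notin\sigma.$$
Consider the map $U\times\R\to\R^\sigma$ that sends $(x,t)$ to $(\log w_i(x)+t)_{i\in\sigma}$. The absolute value of its Jacobian is $D_\sigma(x)$. The number $N_\sigma$ counts the preimages of $(h_i)_{i\in\sigma}$ that satisfy the inequalities above.

A random height has density $e^y\exp(-e^y)$, whose value at $y=\log w_i+t$ is $w_ie^t\exp(-w_ie^t)$. For $i\notin\sigma$, the required inequality has probability $\exp(-w_ie^t)$. Write $Z=\sum_{i\in A}w_i$. By independence and the area formula,
$$\E\,N_\sigma=\int_U\int_\R D_\sigma\,\Big(\prod_{i\in\sigma}w_i\Big)\,e^{(n+1)t}\exp(-Ze^t)\ dt\ d\!\vol.$$
The substitution $y=Ze^t$ gives $\int_\R e^{(n+1)t}\exp(-Ze^t)\,dt=n!/Z^{n+1}$, and the formula follows.
\end{proof}

\paragraph{The average determinant}
It remains to sum over $\sigma$. The next identity holds for any vectors $v_i\in\R^n$ and any probability vector $(\mu_i)$.

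\begin{lemma}\label{binet:lemma}
We have $\sum_\sigma D_\sigma^2\prod_{i\in\sigma}\mu_i=\det Q$, where $\sigma$ runs over the sets of $n+1$ labels.
\end{lemma}

\begin{proof}
By the Cauchy--Binet formula, the sum is the determinant of
$$\sum_i\mu_i\begin{pmatrix}1\\ v_i\end{pmatrix}\begin{pmatrix}1\\ v_i\end{pmatrix}^{T}=\begin{pmatrix}1&\bar v^{T}\\ \bar v&Q+\bar v\bar v^{T}\end{pmatrix}.$$
The Schur complement of the upper left entry is $Q$.
\end{proof}

\begin{proof}[Proof of \ref{main:lemma}]
Expanding $(\sum_i\mu_i)^{n+1}=1$ gives $\sum_\sigma\prod_{i\in\sigma}\mu_i\leqslant1/(n+1)!$. By the Cauchy--Schwarz inequality and Lemma~\ref{binet:lemma}, at every point of $U$ we have
$$\sum_\sigma D_\sigma\prod_{i\in\sigma}\mu_i\leqslant\sqrt{\frac{\det Q}{(n+1)!}}.$$
The number of vertices is at most $\sum_\sigma N_\sigma$. The conclusion now follows from Lemma~\ref{exact:lemma}, because $n!/\sqrt{(n+1)!}=\sqrt{n!/(n+1)}$.
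\end{proof}

\appendix

\section{On entropy and weights}

We construct the function used in Section~\ref{main:section}.

\begin{prop}\label{weights:prop}
Let $s>\ent(M,g)$. There are a smooth triangulation $K$ of $M$ and a continuous compactly supported function $f\geqslant0$ on $\tM$, affine on each simplex of $\tK$, such that $\sum_\gamma f_\gamma^2$ is nowhere zero and~\eqref{gradient:eq} holds inside every $n$-simplex.
\end{prop}

\begin{proof}
Choose $t$ and $\eta>0$ with $\ent(M,g)<t$ and $(1+\eta)t<s$, and fix $o\in\tM$. Smoothing the distance function~\cite{GW}, we get a smooth function $r$ on $\tM$ with $|r-d(\cdot,o)|\leqslant1$ and $|\nabla r|\leqslant1+\eta$. Put $q=e^{-tr/2}$. Since $t$ exceeds the entropy, the series $S=\sum_\gamma q_\gamma^2$ converges uniformly on compact sets. Its sum is continuous, positive and $\Gamma$-invariant.

For $\delta>0$ choose a smooth $\psi\colon[0,\infty)\to[0,\infty)$ that vanishes on $[0,\delta]$ and satisfies $0\leqslant\psi'\leqslant1$ and $\psi(y)\geqslant y-2\delta$. The function $F=\psi\circ q$ is smooth and has compact support. Moreover,
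$$4\sum_\gamma|\nabla F_\gamma|^2\leqslant4\sum_\gamma|\nabla q_\gamma|^2\leqslant(1+\eta)^2t^2S.$$
As $\delta\to0$, the sum $\sum_\gamma F_\gamma^2$ tends to $S$ uniformly on a compact fundamental domain, hence everywhere. So for small $\delta$ the function $F$ satisfies~\eqref{gradient:eq} with strict inequality.

Finally, take finer and finer subdivisions of a smooth triangulation of $M$, with simplices of bounded shape. Let $f$ be the affine interpolation of $F$ on the lifted subdivision. Then $f$ converges to $F$ uniformly, and so does its gradient on the $n$-simplices~\cite[Section 9]{Mu}. The supports stay in a fixed compact set, so only finitely many translates matter on a fundamental domain. Hence $f$ has the required properties once the subdivision is fine enough.
\end{proof}

\section{On simplices in the cube}

We give the cube a measure close to the arcsine measure that appeared in the upper bound, and show that every simplex has small mass. As in the earlier lower bounds~\cite{Sm,Gl}, the main estimate is a form of Hadamard's inequality. Put
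$$\beta_n=\frac{(n+2)^{n+2}}{n!\,(n+1)^{(n+1)/2}}=\frac{e^{n/2+O(\log n)}}{\sqrt{n!}}.$$

\begin{lemma}\label{centroid:lemma}
Let $S\subset[0,1]^n$ be an $n$-simplex, and let $Y\subset S$ be a convex body with centroid $b$. Then
$$\vol(Y)\leqslant\beta_n\prod_{i=1}^n\sqrt{b_i(1-b_i)}.$$
\end{lemma}

\begin{proof}
Let $p_0,\ldots,p_n$ be the vertices of $S$, and put $D=n!\vol(S)$. Let $\lambda_j$ be the barycentric coordinates on $S$, and put $m_j=\lambda_j(b)>0$.

The non-negative affine function $\ell=\sum\lambda_j/m_j$ has mean $n+1$ on $Y$. By Markov's inequality $\vol(Y)\leqslant(n+2)\vol(Y')$, where $Y'=\{x\in S:\ell(x)\leqslant n+2\}$. The cone from the origin over $\lambda(Y')\subset\R^{n+1}$ has volume $\vol(Y')/((n+1)D)$. It lies in the simplex $\{\lambda\geqslant0:\sum\lambda_j/m_j\leqslant n+2\}$, whose volume is $(n+2)^{n+1}\prod m_j/(n+1)!$. Therefore
$$\vol(Y)\leqslant\frac{(n+2)^{n+2}}{n!}\,D\prod_jm_j.$$

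By Lemma~\ref{binet:lemma}, the covariance matrix of the points $p_j$ with probabilities $m_j$ has determinant $D^2\prod m_j$. Its $i$-th diagonal entry is at most $b_i(1-b_i)$, because the coordinates of the $p_j$ lie in $[0,1]$. Hadamard's inequality gives $D\prod\sqrt{m_j}\leqslant\prod\sqrt{b_i(1-b_i)}$. We conclude using $\prod\sqrt{m_j}\leqslant(n+1)^{-(n+1)/2}$.
\end{proof}

\begin{prop}\label{lower:prop}
A covering of $[0,1]^n$ by simplices contained in it has at least $(\pi/\sqrt e)^n\sqrt{n!}\,e^{-O(n^{7/8})}$ members.
\end{prop}

\begin{proof}
Let $\epsilon=n^{-1/4}$ and $k=\lceil n^{3/4}\rceil$, with $n$ large. Put
$$\rho(t)=\big(t(1-t)+\epsilon\big)^{-1/2},\qquad R(x)=\prod_i\rho(x_i).$$
On $[0,1]$ we have $|(\log\rho)'|\leqslant1/(2\epsilon)$. Also $\int_0^1\rho=\pi-2\arctan(2\sqrt\epsilon)\geqslant\pi-4\sqrt\epsilon$. So the integral of $R$ over the cube is at least $\pi^ne^{-O(n^{7/8})}$.

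Let $S$ be an $n$-simplex in the cube. We cover it by a few small pieces, using Maurey's sampling argument~\cite{Pi}. Given $x\in S$, sample $k$ vertices of $S$ independently, with the barycentric coordinates of $x$ as probabilities, and let $y$ be their average. Each coordinate of $y-x$ has mean zero and variance at most $1/(4k)$. So some outcome satisfies $\|y-x\|_1\leqslant n/(2\sqrt k)$. There are at most $(n+1)^k$ possible values of $y$. Hence $S$ is covered by at most $(n+1)^k$ compact convex subsets of $\ell^1$-diameter at most $n/\sqrt k$.

Let $Y$ be one of these subsets, of positive volume and with centroid $b$. On $Y$ we have $R\leqslant R(b)\,e^{n/(2\epsilon\sqrt k)}$, and Lemma~\ref{centroid:lemma} gives $R(b)\vol(Y)\leqslant\beta_n$. Thus
$$\int_SR\leqslant(n+1)^k\,e^{n/(2\epsilon\sqrt k)}\,\beta_n=\frac{e^{n/2+O(n^{7/8})}}{\sqrt{n!}}.$$
Dividing the integral over the cube by this bound gives the result.
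\end{proof}

\end{document}
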